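\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\fU{\mathfrak U}\def\fM{\mathfrak M}\def\fm{\mathfrak m}
\def\fS{\mathfrak S}\def\fL{\mathfrak L}\def\fB{\mathfrak B}\def\fE{\mathfrak E}
\def\be{\mathbf e}\def\bl{\mathbf l}
\def\d{\,{\rm d}}
\def\mes{\operatorname{mes}}\def\cov{\operatorname{cov}}
\def\le{\leqslant}\def\ge{\geqslant}

\begin{document}
\title[Simultaneous values of quadratic forms]{Simultaneous values of $R$ quadratic forms\\ in $2R$ variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $R\ge2$. We show that a non-singular system of $R$ integral quadratic forms in $2R$ variables represents a positive proportion of all integer vectors. If the system has a non-trivial real zero, then it represents almost all vectors that it represents locally. Both results follow from an asymptotic formula for the mean square of the representation function.
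\end{abstract}
\maketitle

\section{Introduction}
Let $R\ge2$ and $n=2R$, and let $Q=(Q_1,\ldots,Q_R)$ be a system of quadratic forms in $n$ variables with integer coefficients. The subject of this paper is the system of equations
\begin{equation}\label{1.1}
Q_i(x)=m_i\qquad(1\le i\le R).
\end{equation}
We assume throughout that $Q$ is \emph{non-singular}, meaning that its Jacobian matrix has rank $R$ at each non-zero complex solution of $Q(x)=0$. Call $m\in\Z^R$ \emph{admissible} if \eqref{1.1} is soluble in $\Z_p^n$ for every prime $p$. Let $E(N)$ be the number of admissible $m\in[-N,N]^R$ for which \eqref{1.1} has no solution in $\Z^n$.

\begin{theorem}\label{T1}
Suppose that $Q(x)=0$ has a non-zero real solution. Then $E(N)=o(N^R)$ as $N\to\infty$.
\end{theorem}

Earlier conclusions of this kind need more variables. Heath-Brown and Pierce \cite{HBP} treated pairs of forms in five or more variables, and Pierce, Schindler and Wood \cite{PSW} treated generic triples in ten or more. Recently Kim and Yeon \cite{KY} used theta functions to count zeros of non-singular systems in $4R+1$ variables. That is the limit set by square-root cancellation, and the corresponding limit for results about almost all $m$ is $2R+1$. Theorem \ref{T1} passes this limit for every $R\ge2$. Its hypothesis cannot be omitted: it is shown in \cite[\S1]{HBP} that, for large primes $L$, the pair $x_1^2+x_3^2+x_4^2$, $x_2^2+x_3^2+Lx_4^2$ misses a positive proportion of the vectors that it represents over $\R$ and over every $\Z_p$.

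For general $m$, the variety \eqref{1.1} is the complement of a smooth anticanonical divisor in a Fano variety, which is a quartic del Pezzo surface when $R=2$. The problem is therefore critical in the same sense as that of sums of three cubes. For three cubes, the analogue of Theorem \ref{T1} is known only subject to unproved hypotheses, by work of Wang \cite{W1}. For Markoff surfaces, whose divisor at infinity is a triangle, it is due to Ghosh and Sarnak \cite{GS}.

We derive Theorem \ref{T1} from a mean value. For a real weight $w\in C_c^\infty(\R^n)$, put
$$r_w(m)=\sum_{x\in\Z^n,\ Q(x)=m}w(x/X).$$
Let $\sigma_w$ be the density of the image of the measure $w(x)\d x$ under $Q$, and write
$$\chi_\infty(w)=\int_{\R^R}\sigma_w(t)^2\d t,\qquad \chi_p=\lim_{h\to\infty}p^{-3Rh}M(p^h),$$
where $M(q)$ counts the pairs $x,y$ modulo $q$ with $Q(x)\equiv Q(y)$. Let $\mathcal G$ be the group of $g\in{\rm GL}_n(\Q)$ with $Q\circ g=Q$. We shall see that it has at most $2^n$ elements, each satisfying $g^2=1$. Put
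$$\fL(w)=\sum_{g\in\mathcal G}\frac1{[\Z^n:\Z^n\cap g\Z^n]}\int_{\R^n}w(x)w(gx)\d x .$$

\begin{theorem}\label{T2}
The integral $\chi_\infty(w)$ and the product $\fS=\prod_p\chi_p$ converge absolutely, and as $X\to\infty$ one has
$$\sum_{m\in\Z^R}r_w(m)^2=\bigl(\fS\chi_\infty(w)+\fL(w)+o(1)\bigr)X^n .$$
\end{theorem}

The first term comes from the major arcs. The second counts the points on the linear spaces $y=gx$ inside the variety $Q(x)=Q(y)$, and comes from the minor arcs. Hooley \cite{Hoo} conjectured a formula of this shape for sums of three cubes. No real zero is required in Theorem \ref{T2}, nor in the following consequence.

\begin{corollary}\label{C3}
For large $N$, the set $Q(\Z^n)$ has $\gg N^R$ elements in $[-N,N]^R$.
\end{corollary}

In particular, the admissible vectors have positive lower density. The corollary fails for $R=1$, as sums of two squares show. It also fails for every system in fewer than $2R$ variables that has no non-trivial real zero.

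Our treatment of the minor arcs views the square of the generating function as a function on a space of lattices, as in work of Marklof \cite{Mar} and of Buterus, G\"otze, Hille and Margulis \cite{BGHM}. We apply theorems of Ratner \cite{Rat} and Shah \cite{Sha} on compact parts of that space, and for this reason we obtain no explicit error term. The cusp is controlled by the height functions of Eskin, Margulis and Mozes \cite{EMM}, in the form given to them by Benoist and Quint \cite{BQ}. In $2R$ variables these bound every moment of the height of order less than one, whereas we need the first moment. We gain the missing amount from a determinant argument in the spirit of Bombieri and Pila \cite{BP}.

Theorem \ref{T1} and Corollary \ref{C3} are deduced from Theorem \ref{T2} in \S2. The passage to lattices is made in \S3, and the major arcs are evaluated in \S4. In \S\S5 and 6 we estimate how fast a subspace can contract on average. This leads in \S\S7 and 8 to a bound for the frequency of large heights, and the minor arcs are evaluated in \S9.

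We write $e(z)=e^{2\pi iz}$, and $|\cdot|$ for the Euclidean norm on a space or on its exterior powers. Implicit constants may depend on $Q$, on $w$, and on any exponents that have been fixed. We put $\fU=[0,1)^R$.

\section{Deductions from the mean value}
For Corollary \ref{C3}, take $X=N^{1/2}$ and a non-zero weight $w\ge0$ supported where $\max|Q_i|\le1$. Then $\sum r_w(m)\gg X^n$, while $\sum r_w(m)^2\ll X^n$ by Theorem \ref{T2}. Cauchy's inequality shows that $r_w(m)>0$ for $\gg X^n=N^R$ vectors $m$.

For Theorem \ref{T1} we use the variance method of Ghosh and Sarnak \cite{GS}, Diaconu \cite{Dia} and Wang \cite{W2}, in which the weight extends far along the real fibres. Put
$$S(q,a)=\sum_{x\bmod q}e(a\cdot Q(x)/q),\qquad \mathcal A(q)=\sum_{\substack{a\bmod q\\ (a,q)=1}}|q^{-n}S(q,a)|^2,$$
where $a$ has $R$ coordinates. Then $\mathcal A$ is multiplicative, and $\chi_p=\sum_h\mathcal A(p^h)$. Also put
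$$\tau_q(m)=q^{-R}\,\#\{x\bmod q:Q(x)\equiv m\}.$$
This is multiplicative in $q$. As a function of $m$ it has mean $1$ and, by orthogonality, mean square $\fS_q=\sum_{l\mid q}\mathcal A(l)$.

\begin{lemma}\label{L21}
For each $\eta>0$ there is $\delta>0$ such that, for every $q$, the admissible $m$ with $\tau_q(m)<\delta$ have upper density at most $\eta$.
\end{lemma}

\begin{proof}
Choose $p_0$ with $\prod_{p>p_0}\chi_p<1+\eta/8$, and let $q_1$ be the part of $q$ composed of primes exceeding $p_0$. By Chebyshev's inequality, $\tau_{q_1}(m)\ge\frac12$ outside a set of density at most $\eta/2$.

The critical values of $Q$ are zeros of a non-zero polynomial $\Pi$ with integer coefficients. Choose $j$ so that the $m$ with $p^j\mid\Pi(m)$ for some $p\le p_0$ have density at most $\eta/2$. The Jacobian matrix has full rank on the compact set of $x\in\Z_p^n$ with $p^j\nmid\Pi(Q(x))$. Hence there is an $l$ such that, for all $p\le p_0$ and all such $x$, one of its maximal minors is not divisible by $p^l$. Hensel's lemma then gives $\tau_{p^h}(Q(x))\ge p^{-2lR}$ for every $h$. We may take $\delta=\frac12\prod_{p\le p_0}p^{-2lR}$.
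\end{proof}

Let $x_0\ne0$ be a real zero of $Q$. Take a ball about $x_0$ on which $Q$ is a submersion, small enough that its dilates by the powers of $2$ are disjoint. Let $\psi\ge0$ be smooth and compactly supported in this ball, with $\psi(x_0)>0$. Then $\sigma_\psi$ and $\sigma_{\psi^2}$ are continuous, and we may normalise so that $\sigma_\psi(0)=2$. Fix a non-negative $\omega\in C_c^\infty(\R^R)$ equal to $1$ on $[-1,1]^R$, and put
$$w(x)=\omega(Q(x))\,J^{-1}\sum_{J<j\le2J}\psi(2^{-j}x).$$
Since $n=2R$, the weight $\psi(2^{-j}x)$ has density $\sigma_\psi(4^{-j}t)$. Thus $\sigma_w$ is continuous, and $\sigma_w\ge1$ on $[-1,1]^R$ when $J$ is large. Moreover,
\begin{equation}\label{2.1}
2^{-n}\fL(w)\le\int w(x)^2\d x=J^{-2}\sum_{J<j\le2J}\int\omega(t)^2\sigma_{\psi^2}(4^{-j}t)\d t\le CJ^{-1},
\end{equation}
with $C$ independent of $J$.

Take $X=N^{1/2}$, and keep $q$ and $J$ fixed. Splitting $x$ and $m$ respectively into classes modulo $q$ and passing to Riemann integrals, we find that both of the sums
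$$\sum_m r_w(m)\tau_q(m)\sigma_w(m/N),\qquad\sum_m\tau_q(m)^2\sigma_w(m/N)^2$$
are equal to $(\fS_q\chi_\infty(w)+o(1))N^R$. Theorem \ref{T2} therefore gives
$$\sum_m\bigl(r_w(m)-\tau_q(m)\sigma_w(m/N)\bigr)^2=\bigl((\fS-\fS_q)\chi_\infty(w)+\fL(w)+o(1)\bigr)N^R.$$
A vector counted by $E(N)$ with $\tau_q(m)\ge\delta$ contributes at least $\delta^2$ on the left. By Lemma \ref{L21},
$$\limsup_{N\to\infty}N^{-R}E(N)\le2^R\eta+\delta^{-2}\bigl((\fS-\fS_q)\chi_\infty(w)+\fL(w)\bigr).$$
First let $q$ tend to infinity through the factorials, then let $J\to\infty$ using \eqref{2.1}, and finally let $\eta\to0$. This proves Theorem \ref{T1}.

\section{Forms and lattices}
Write $Q_i(x)=\frac12x^{\rm t}A_ix$, where $A_i$ is symmetric and integral with even diagonal, and put $A_\alpha=\sum\alpha_iA_i$.

\begin{lemma}\label{L31}
{\rm(a)} If $\alpha\in\C^R$ is non-zero, then $A_\alpha$ has rank at least $R+1$.

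{\rm(b)} Let $0\ne V\subseteq W$ be subspaces of $\R^n$ with $\dim V+\dim W=n$. Then $x^{\rm t}A_iy\ne0$ for some $x\in V$, $y\in W$ and $i$.

{\rm(c)} There are $\alpha',\alpha''\in\Z^R$ such that $B=A_{\alpha'}$ is invertible and $T=B^{-1}A_{\alpha''}$ has $n$ distinct eigenvalues.
\end{lemma}

\begin{proof}
On the kernel of $A_\alpha$, the system $Q=0$ reduces to $R-1$ equations. If that kernel had dimension at least $R$, it would contain a non-trivial zero of $Q$, and this zero would be singular. This proves (a).

If (b) fails, then $Q$ vanishes on $V$, and each $A_i$ maps $V$ into a fixed space of the same dimension. Since $R\ge2$, some $A_\alpha$ with $\alpha\in\C^R\setminus\{0\}$ annihilates a non-zero vector of $V\otimes\C$. That vector is a singular zero.

By Bertini's theorem, two general linear combinations of the $Q_i$ form a non-singular pair, and they may be chosen with integer coefficients. The determinant of their pencil has $n$ distinct linear factors \cite[Proposition 2.1]{HBP}, and (c) follows.
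\end{proof}

We shall compare $Q$ with a larger system, whose mean value can be computed directly. Extend $A_1,\ldots,A_R$ to a basis $A_1,\ldots,A_{R^*}$ of the rational span of the $A_i$ and the symmetric matrices $BT^j$ $(j\ge0)$. We take the new matrices to be integral with even diagonal, and write $Q_i$ for the associated forms. Note that $R^*\ge n$.

\begin{lemma}\label{L32}
The group $\mathcal G$ has at most $2^n$ elements, each with $g^2=1$, and
$$\sum_{\substack{x,y\in\Z^n\\ Q_i(x)=Q_i(y)\ (1\le i\le R^*)}}w(x/X)w(y/X)=(\fL(w)+o(1))X^n.$$
\end{lemma}

\begin{proof}
The space $\Q^n$ is the direct sum of its minimal $T$-invariant subspaces, and every invariant subspace is a sum of some of them. As $T$ is self-adjoint for $B$, these summands are mutually orthogonal for $B$, and so each is non-degenerate. Let $\mathcal G_0$ be the group of maps acting as $\pm1$ on each summand.

Suppose that $x,y\in\Q^n$ satisfy $x^{\rm t}BT^jx=y^{\rm t}BT^jy$ for all $j$. Then the invariant subspaces generated by $x+y$ and by $x-y$ are orthogonal, and so have no summand in common. Hence $y=gx$ for some $g\in\mathcal G_0$.

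An element of $\mathcal G$ preserves the forms $B$ and $BT$. It therefore commutes with $T$ and preserves every $BT^j$. Since $\Q^n$ is not a finite union of proper subspaces, it follows that $\mathcal G\subseteq\mathcal G_0$. For $g\in\mathcal G_0\setminus\mathcal G$, the condition $Q(gx)=Q(x)$ holds for only $O(X^{n-1})$ of the relevant $x$. The same bound applies to the intersection of two of the spaces $y=gx$. The lemma follows on summing over the spaces with $g\in\mathcal G$.
\end{proof}

We extend the notation $A_\alpha$ to $\alpha\in\R^{R^*}$, regarding $\R^R$ as the span of the first $R$ coordinates. Define elements of $G={\rm Sp}_{2n}(\R)$ by
$$a_X(x,y)=(X^{-1}x,Xy),\qquad u_\alpha(x,y)=(x,y+A_\alpha x)\qquad(x,y\in\R^n).$$
They satisfy $a_Xu_\alpha=u_{X^2\alpha}a_X$.

By a lattice in $\R^{2n}$ we always mean one of the form $\Lambda=g\Z^{2n}$ with $g\in G$. If a subspace $L$ is spanned by vectors of $\Lambda$, let $\cov(L)$ be the covolume of $\Lambda\cap L$ in $L$, with $\cov(0)=1$. The \emph{height} of $\Lambda$ is
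$$\Delta(\Lambda)=\max_L\cov(L)^{-1}.$$
We use the following standard consequences of reduction theory. The height is continuous, and the lattices of bounded height form a relatively compact set. A lattice has $O(r^{2n}\Delta(\Lambda))$ points of length at most $r$, for $r\ge1$. Every non-zero element of $\wedge^k\Lambda$ has length $\gg\Delta(\Lambda)^{-1}$.

Our generating function is
$$f(\alpha)=\sum_{x\in\Z^n}w(x/X)e(\tfrac12x^{\rm t}A_\alpha x).$$
Let $\Gamma$ be the subgroup of ${\rm Sp}_{2n}(\Z)$ preserving the function $(-1)^{h\cdot l}$ on $\Z^n\times\Z^n$. It has finite index, and contains $u_\alpha$ whenever $\alpha$ is integral. Introduce the Schwartz function
$$K(x,y)=\int_{\R^n}w(t+\tfrac12x)w(t-\tfrac12x)e(t\cdot y)\d t,$$
and the continuous function on $G/\Gamma$ given by
$$F(g\Gamma)=\sum_{h,l\in\Z^n}(-1)^{h\cdot l}K(g(h,l)).$$
Write the two variables in $|f(\alpha)|^2$ as $x+h$ and $x$, and apply Poisson summation in $x$. This gives
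\begin{equation}\label{3.1}
|f(\alpha)|^2=X^nF(a_Xu_\alpha\Gamma),\qquad\text{where}\qquad F(g\Gamma)\ll\Delta(g\Z^{2n}).
\end{equation}

Let $\be\in\wedge^n\R^{2n}$ be the product of the first $n$ standard basis vectors. The coordinates of $u_\alpha\be$ are, up to sign, the minors of $A_\alpha$ of all orders. They include $1$ and the entries of $A_\alpha$.

For $Y\ge1$ one has $a_Y\be=Y^{-n}\be$. The other eigenvalues of $a_Y$ on $\wedge^n$ are at least $Y^{2-n}$, and those on $\wedge^k$ with $k\ne n$ are at least $Y^{1-n}$. Suppose then that $0<\eta\le\frac14$, that $Y$ is large, and that $\bl\in\wedge^k\R^{2n}$ satisfies $|\bl|\ge Y^{-\eta}$ and $|a_Y\bl|\le Y^{\eta-n}$. It follows that
\begin{equation}\label{3.2}
k=n,\qquad\bl=\mu\be+O(Y^{\eta-2}),\qquad Y^{-\eta}\ll|\mu|\le Y^\eta,
\end{equation}
where $\mu$ is the $\be$-coordinate of $\bl$.

Put $\varpi=1/(4n+12)$ and $P=X^{2\varpi}$. For $\nu\in\{R,R^*\}$, let $\fM_\nu$ be the set of $\alpha\in[0,1)^\nu$ such that $|\alpha-a/q|\le PX^{-2}$ for some $q\le P$ and $a\in\Z^\nu$. Let $\fm_\nu$ be its complement in $[0,1)^\nu$. Thus
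\begin{equation}\label{3.3}
\mes(\fM_\nu)\ll P^{2\nu+1}X^{-2\nu}.
\end{equation}

\begin{lemma}\label{L33}
If $X$ is large and $\alpha\in\fm_\nu$, then $\Delta(a_Xu_\alpha\Z^{2n})\le X^{n-\varpi}$.
\end{lemma}

\begin{proof}
Otherwise \eqref{3.2} applies, with $Y=X$ and $\eta=\varpi$, to $\bl=u_\alpha\bl_0$ for some non-zero integral $\bl_0$. The map $u_\alpha$ does not change the $\be$-coordinate, so $\mu$ is a non-zero integer. From $\bl_0=\mu u_{-\alpha}\be+O(X^{\varpi-2})$ we see that the entries of $\mu A_\alpha$ lie within $O(X^{\varpi-2})$ of integers. Since the $A_i$ are linearly independent, there is a positive integer $q\ll X^\varpi$ for which $q\alpha$ lies within $O(X^{\varpi-2})$ of $\Z^\nu$. Hence $\alpha\in\fM_\nu$.
\end{proof}

By orthogonality, the sum in Theorem \ref{T2} is $\int_\fU|f(\alpha)|^2\d\alpha$. We evaluate the contributions of $\fM_R$ and $\fm_R$ in turn.

\section{The major arcs}
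Put $v(\beta)=\int w(x)e(\beta\cdot Q(x))\d x$. By Lemma \ref{L31}(a) and compactness, $A_\beta$ has $R+1$ singular values that are $\gg|\beta|$. Consequently
$$|v(\beta)|^2=\int_{\R^n}K(x,A_\beta x)\d x\ll(1+|\beta|)^{-R-1}.$$
Plancherel's theorem shows that $\sigma_w$ exists in $L^2$, and that $\chi_\infty(w)=\int|v(\beta)|^2\d\beta$.

Next, $|S(q,a)|^2$ is at most $q^n$ times the number of solutions of $A_ah\equiv0$ modulo $q$. Suppose that $(a,q)=1$. By Lemma \ref{L31}(a) and the Nullstellensatz, the greatest common divisor of $q$ and the minors of $A_a$ of order $R+1$ is bounded. The Smith normal form then shows that the congruence has $O(q^{R-1})$ solutions, whence $\mathcal A(q)\ll q^{-1}$. A prime $p$ divides $\det A_a$ for only $O(p^{R-1})$ classes $a$, and so $\mathcal A(p)\ll p^{-R}+p^{-2}$. It follows that $\chi_p=1+O(p^{-2})$, and that $\fS=\sum_q\mathcal A(q)$ converges absolutely.

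When $q\le P$ and $|\beta|\le PX^{-2}$, splitting $x$ into classes modulo $q$ gives
$$f(a/q+\beta)=X^nq^{-n}S(q,a)v(X^2\beta)+O(P^2X^{n-1}).$$
The balls making up $\fM_R$ are disjoint modulo $1$. By \eqref{3.3}, the error term contributes $O(P^{n+3}X^{n-1})=o(X^n)$ to the integral of $|f|^2$. We conclude that
\begin{equation}\label{4.1}
\int_{\fM_R}|f(\alpha)|^2\d\alpha=(\fS\chi_\infty(w)+o(1))X^n.
\end{equation}

\section{The integrability of the discriminant}
The hypersurface $\det A_\alpha=0$ may be singular. The following lemma limits how bad its singularities can be.

\begin{lemma}\label{L51}
There is a number $\rho$ with $\frac12<\rho<R/(n-1)$ such that $|\det A_\alpha|^{-\rho}$ is integrable over the unit sphere of $\R^R$.
\end{lemma}

\begin{proof}
We work first over $\C$, where Gaussian integrals are positive. Let $\lambda_j(\alpha)$ be the singular values of $A_\alpha$. A unitary change of variables takes $z^{\rm t}A_\alpha z$ to $\sum\lambda_jz_j^2$, and so
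$$\int_{\C^n}e^{-\pi|z|^2}e\bigl({\rm Re}(\alpha\cdot Q(z))\bigr)\d z=\prod_{j=1}^n(1+\lambda_j(\alpha)^2)^{-1/2}.$$
Hence, for $Z\ge2$,
\begin{equation}\label{5.1}
\int_{\C^R}e^{-\pi|\alpha|^2/Z^2}\prod_j(1+\lambda_j(\alpha)^2)^{-1/2}\d\alpha=Z^{2R}\int_{\C^n}e^{-\pi|z|^2-\pi Z^2|Q(z)|^2}\d z.
\end{equation}
By non-singularity and homogeneity, the set where $r\le|z|\le2r$ and $|Q(z)|\le\delta$ has volume $O(\min\{r^{4R},\delta^{2R}\})$. Summing over dyadic $r$, we see that the right hand side of \eqref{5.1} is $O(\log Z)$. For $1\le r_0\le Z$, polar coordinates show that the left hand side is
$$\gg\log(Z/r_0)\int_{|\alpha|=1}\prod_j(r_0^{-2}+\lambda_j(\alpha)^2)^{-1/2}\d\alpha .$$
Let $Z\to\infty$, and then let $r_0\to\infty$. We find that $|\det A_\alpha|^{-1}$ is locally integrable on $\C^R\setminus\{0\}$.

Now take an embedded resolution of the hypersurface $\det A_\alpha=0$ away from the origin, defined over $\R$ \cite{Hir}. In local coordinates, the determinant and the Jacobian of the resolution are units times monomials $\prod z_i^{N_i}$ and $\prod z_i^{\nu_i-1}$. The integrability just proved means that $N_i<2\nu_i$ for each of the finitely many divisors involved. Over $\R$, the function $|\det A_\alpha|^{-\rho}$ is locally integrable provided that $\rho N_i<\nu_i$ for all of them. This holds for every $\rho$ sufficiently close to $\frac12$.
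\end{proof}

\section{The contraction of subspaces}
Let $L\subseteq\R^{2n}$ be a subspace of dimension $k$, and let $\bl$ span $\wedge^kL$. Put $\phi_L(g)=|\bl|/|g\bl|$. When $U=U_1U_2$ with $U_1,U_2\ge1$, one has
$$a_Uu_{\gamma+\beta/U_1^2}=a_{U_2}u_\beta a_{U_1}u_\gamma .$$
For measurable $\fB\subseteq\fU$, put $\fB'=\fB-U_1^{-2}\fU\subseteq[-1,1]^R$. Averaging over $\beta\in\fU$ gives
\begin{equation}\label{6.1}
\int_\fB\phi_L(a_Uu_\alpha)\d\alpha\le\int_{\fB'}\phi_L(a_{U_1}u_\gamma)\int_\fU\phi_{a_{U_1}u_\gamma L}(a_{U_2}u_\beta)\d\beta\d\gamma .
\end{equation}

Suppose that $1\le k\le n$. On diagonalising the form $|x|^2$ on $L$, we obtain an orthonormal basis $(c_ix_i,s_iy_i)$ of $L$. Here $c_1\ge\ldots\ge c_k\ge0$, $s_i=(1-c_i^2)^{1/2}$, and $\{x_i\}$ and $\{y_i\}$ are orthonormal systems in $\R^n$. The word isotropic refers to the symplectic form. All estimates in this section are uniform in $L$ and in $U\ge1$. Put $\eta_0=(2\rho-1)/(n+1)$.

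\begin{lemma}\label{L61}
When $1\le k\le n$, the integral $I=\int_{[-1,1]^R}\phi_L(a_Uu_\alpha)\d\alpha$ is $O(1)$. Suppose further that $L$ is isotropic, that no $c_i$ lies in $(U^{-2},U^{-\eta_0})$, and that fewer than $n$ of the $c_i$ exceed $U^{-2}$. Then $I\ll U^{-\eta_0}$.
\end{lemma}

\begin{proof}
We may suppose that $U$ is large. Let $M_\alpha$ be the $n\times k$ matrix with columns $c_iA_\alpha x_i+s_iy_i$, and let $\lambda_i$ be its singular values. If $z\in L$ has coordinates $t\in\R^k$, then
$$|a_Uu_\alpha z|^2\asymp U^{-2}|t|^2+U^2|M_\alpha t|^2 .$$
Therefore
\begin{equation}\label{6.2}
\begin{split}
\phi_L(a_Uu_\alpha)&\asymp U^k\prod_{i=1}^k\min\{1,U^{-2}/\lambda_i\}\\
&\asymp U^k\mes\{\xi\in\R^n:|\xi|\le1,\ |M_\alpha^{\rm t}\xi|\le U^{-2}\}.
\end{split}
\end{equation}
Write $\tilde c_i=\max\{c_i,U^{-2}\}$. Every $\xi$ counted here lies in
$$\mathfrak K=\{\xi:|\xi|\le1,\ |y_i\cdot\xi|\le C\tilde c_i\ (1\le i\le k)\},$$
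for a suitable constant $C$. If the same $\xi$ is counted for two values of $\alpha$, then their difference $\beta$ satisfies
\begin{equation}\label{6.3}
|c_ix_i\cdot A_\beta\xi|\le2U^{-2}\qquad(1\le i\le k).
\end{equation}
Let $\mathcal V(\beta)$ be $U^k$ times the measure of the set of $\xi\in\mathfrak K$ satisfying \eqref{6.3}. Fubini's theorem gives $I\ll\int_{[-2,2]^R}\mathcal V(\beta)\d\beta$. We may either ignore \eqref{6.3}, or take $A_\beta\xi$ as a new variable and retain the first $l$ conditions. Thus, for $0\le l\le k$,
\begin{equation}\label{6.4}
\mathcal V(\beta)\ll U^k\min\Bigl\{\prod_{i\le k}\tilde c_i,\ \frac{|\beta|^{n-l}}{|\det A_\beta|}\prod_{i\le l}\frac{U^{-2}}{\tilde c_i}\Bigr\}.
\end{equation}

Take $l=k$, and put $Z=U^k\prod\tilde c_i$. Then $\mathcal V(\beta)\ll\min\{Z,Z^{-1}|\det A_\beta|^{-1}\}$. Since $n=2R$, one has for $D>0$ the identity
$$\int_0^\infty\min\{Z,(ZDr^n)^{-1}\}r^{R-1}\d r=2R^{-1}D^{-1/2}.$$
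Polar coordinates and Lemma \ref{L51} now show that $I\ll1$.

Under the further hypotheses, let $k_1<n$ be the number of $i$ with $c_i\ge U^{-\eta_0}$, and put $k_2=k-k_1$. With $l=k_1$, the bound \eqref{6.4} yields
$$\mathcal V(\beta)\ll\min\{U^{k_1-k_2},\ U^{k_2-k_1+n\eta_0}|\beta|^{n-k_1}|\det A_\beta|^{-1}\}.$$
If $k_1<k_2$, the first term suffices. If $k_1>k_2$, take the geometric mean of the two terms with weights $1-\rho$ and $\rho$. Since $\rho k_1<R$, Lemma \ref{L51} gives
$$I\ll U^{1-2\rho+n\eta_0}\int_{[-2,2]^R}|\beta|^{\rho(n-k_1)}|\det A_\beta|^{-\rho}\d\beta\ll U^{-\eta_0}.$$

Suppose finally that $k_1=k_2$. Let $V$ be spanned by the $x_i$ with $i\le k_1$, and let $W$ be the orthogonal complement of the $y_j$ with $j>k_1$. Then $\dim V+\dim W=n$. Isotropy means that $c_is_jx_i\cdot y_j=c_js_ix_j\cdot y_i$, and so $x_i\cdot y_j\ll U^{\eta_0-2}$ for $i\le k_1<j$. Any limit of such pairs, as $U\to\infty$, therefore has $V\subseteq W$.

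Let $\pi$ be the orthogonal projection onto $W$. By Lemma \ref{L31}(b) and compactness, there is an $i\le k_1$ for which the linear map $\beta\mapsto\pi A_\beta x_i$ has norm $\gg1$. Retaining only this condition in \eqref{6.3}, we obtain
$$\mathcal V(\beta)\ll\min\{1,U^{\eta_0-2}|\pi A_\beta x_i|^{-1}\}.$$
Hence $I\ll U^{\eta_0-2}\log U$, which completes the proof.
\end{proof}

\begin{lemma}\label{L62}
There is $\delta_1>0$ with the following property. If $L\ne0$ is isotropic, and either $k<n$ or $c_k\le U^{-2}$, then $\int_\fU\phi_L(a_Uu_\alpha)\d\alpha\ll U^{-\delta_1}$.
\end{lemma}

\begin{proof}
As $U_1$ runs through the numbers $U^{(\eta_0/2)^j}$ with $0\le j\le n$, the intervals $(U_1^{-2},U_1^{-\eta_0})$ are disjoint. One of them contains no $c_i$. Use this value of $U_1$ in \eqref{6.1}. The first part of Lemma \ref{L61} bounds the inner integral, and the second part bounds the outer one. We may take $\delta_1=\eta_0(\eta_0/2)^n$.
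\end{proof}

\begin{lemma}\label{L63}
There is $\theta\in(0,\frac12)$ such that every isotropic $L\ne0$ satisfies
$$\int_\fU\phi_L(a_Uu_\alpha)^{1-\theta}\d\alpha\ll U^{-n\theta}.$$
\end{lemma}

\begin{proof}
One always has $U^{-n}\ll\phi_L(a_Uu_\alpha)\ll U^n$. For $1\ll Z\ll U^{2n}$, let $\fB$ be the set of $\alpha\in\fU$ with $\phi_L(a_Uu_\alpha)\le U^n/Z$. We claim that
\begin{equation}\label{6.5}
\int_\fB\phi_L(a_Uu_\alpha)\d\alpha\ll Z^{-\delta_1/(6n)}.
\end{equation}
Summation over dyadic values of $Z$ then proves the lemma for any positive $\theta<\delta_1/(6n)$.

When $Z$ is bounded or $k<n$, the claim follows from Lemma \ref{L61} or Lemma \ref{L62}. Otherwise put $U_2=Z^{1/(6n)}$ and $U_1=U/U_2$, and let $\alpha\in\fB$. By \eqref{6.2}, some singular value of $M_\alpha$ is $\gg U^{-2}Z^{1/n}=U_1^{-2}U_2^4$. Hence there is a unit vector $z\in L$ for which $u_\alpha z=(x,y)$ has $|x|\le1$ and $|y|\gg U_1^{-2}U_2^4$. Since $Z$ is large, these bounds persist when $\alpha$ is changed by $O(U_1^{-2})$. For each $\gamma\in\fB'$, the space $a_{U_1}u_\gamma L$ therefore contains a non-zero vector $(x',y')$ with $|x'|\le U_2^{-2}|y'|$. Lemma \ref{L62} bounds the inner integral in \eqref{6.1} by $O(U_2^{-\delta_1})$, and Lemma \ref{L61} then gives \eqref{6.5}.
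\end{proof}

\section{Excursions into the cusp}
In this section and the next, $\Lambda_0=u_\gamma\Z^{2n}$ for some $\gamma\in[0,1)^{R^*}$, and all estimates are uniform in $\Lambda_0$. We write $\Lambda(X,\alpha)=a_Xu_\alpha\Lambda_0$. The next lemma classifies $\alpha$ by the last scale at which this lattice had bounded height. Its proof follows the method of \cite{EMM} and \cite{BQ}.

\begin{lemma}\label{L71}
Let $\varepsilon>0$. There are constants $U>1$ and $C$ with the following property. For each $X\ge1$, the cube $\fU$ is a disjoint union of sets $\fU(Y)$, indexed by the powers $Y$ of $U$ in $[1,X]$, such that $\Delta(\Lambda(X/Y,\alpha))\le C$ on $\fU(Y)$, and
$$\int_{\fU(Y)}\Delta(\Lambda(X,\alpha))^{1-\theta}\d\alpha\le CY^{\varepsilon-n\theta}.$$
\end{lemma}

\begin{proof}
Let $U$ be a large integer. Choose $\kappa\in(0,1)$ so that $\Delta(\Lambda_0)\le\kappa^{-1}$, and so that
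$$\kappa^{1/2}\le\phi_L(a_Uu_\beta)\le\kappa^{-1/2}$$
for all subspaces $L$ and all $\beta\in\fU$. Given a lattice $\Lambda$ and a subspace $L$ of dimension $k$ spanned by lattice vectors, put
$$\Omega_L=\kappa^{k(2n-k)}\cov(L)^{-1},\qquad\Omega(\Lambda)=\max_L\Omega_L .$$
Thus $\kappa^{n^2}\Delta\le\Omega\le\Delta$. Let $\mathcal F$ be the set of $L$ with $\Omega_L>\kappa\,\Omega(\Lambda)$. By the choice of $\kappa$,
$$\Omega(a_Uu_\beta\Lambda)=\max_{L\in\mathcal F}\phi_L(a_Uu_\beta)\Omega_L\qquad(\beta\in\fU).$$

One has $\cov(L\cap L')\cov(L+L')\le\cov(L)\cov(L')$; see \cite[Lemma 5.6]{EMM}. If $L$, $L'$ and $L\cap L'$ have dimensions $k$, $k'$ and $j$, it follows that
$$\Omega_L\Omega_{L'}\le\kappa^{2(k-j)(k'-j)}\Omega(\Lambda)^2 .$$
Hence $\mathcal F$ is totally ordered by inclusion. In every lattice, a subspace and its symplectic complement have the same covolume. So $\mathcal F$ is closed under taking complements, and in each complementary pair one member is isotropic. If $\Omega(\Lambda)>\kappa^{-1}$, then $0\notin\mathcal F$, and the maximum above may be taken over at most $n$ non-zero isotropic subspaces.

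Let $b$ run over $\{0,1,\ldots,U^2-1\}^R$, and put $g_b=a_Uu_{b/U^2}$. A change of $O(U^{-2})$ in $\alpha$ alters $\phi_L(a_Uu_\alpha)$ by a factor bounded independently of $U$. If $U$ is large in terms of $\varepsilon$, Lemma \ref{L63} therefore gives
\begin{equation}\label{7.1}
U^{-2R}\sum_b\Omega(g_b\Lambda)^{1-\theta}\le U^{\varepsilon-n\theta}\Omega(\Lambda)^{1-\theta}\qquad\text{whenever }\Omega(\Lambda)>\kappa^{-1}.
\end{equation}

Expand $\alpha\in\fU$ as $\sum_{i\ge1}b_iU^{-2i}$. The digits $b_i$ are independent and uniformly distributed. Put $\Lambda_i=g_{b_i}\Lambda_{i-1}$, so that $\Lambda(U^i,\alpha)=u_\beta\Lambda_i$ for some $\beta\in\fU$. Define $l$ by $U^l\le X<U^{l+1}$. Let $\fU(U^j)$ be the set of $\alpha$ for which $l-j$ is the largest index $i\le l$ with $\Omega(\Lambda_i)\le\kappa^{-1}$. The first assertion of the lemma is then clear, as is the second when $j=0$. When $j\ge1$, the number $\Omega(\Lambda_{l-j+1})$ is bounded on $\fU(U^j)$. We obtain the second assertion by applying \eqref{7.1} to the digits $b_l,b_{l-1},\ldots,b_{l-j+2}$ in turn.
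\end{proof}

Taking $\varepsilon<n\theta$ and summing over $Y$, we see in particular that
\begin{equation}\label{7.2}
\int_\fU\Delta(\Lambda(X,\alpha))^{1/2}\d\alpha\ll1\qquad(X\ge1).
\end{equation}

\section{The fastest excursions}
Lemma \ref{L71} is not strong enough when the height grows at nearly the greatest possible rate. We show that such growth is rare by means of a determinant.

Let $\mathcal W\subseteq\wedge^n\R^{2n}$ be the span of the vectors $u_\beta\be$ with $\beta\in\R^R$, and let $D$ be its dimension. Fix a basis of $\mathcal W$, and let $\Psi(\beta_1,\ldots,\beta_D)$ be the determinant of $u_{-\beta_1}\be,\ldots,u_{-\beta_D}\be$. This is a non-zero polynomial.

\begin{lemma}\label{L81}
The polynomial $\Psi$ is homogeneous, and its degree $d$ satisfies $2d\ge nD+1$.
\end{lemma}

\begin{proof}
The part of $u_\beta\be$ of degree $j$ in $\beta$ lies in the eigenspace on which $a_X$ acts by $X^{2j-n}$. Its coordinates are, up to sign, the minors of $A_\beta$ of order $j$. Let $\mathcal W_j$ be the span of these parts, and let $D_j$ be its dimension. Then $\mathcal W=\bigoplus_j\mathcal W_j$, and $\Psi$ is homogeneous of degree $d=\sum_jjD_j$.

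The maps $(x,y)\mapsto(0,Bx)$ and $(x,y)\mapsto(B^{-1}y,0)$ generate a copy of $\mathfrak{sl}_2$. Let $\mathcal N$ be the action of the first of them on $\wedge^n\R^{2n}$. It preserves $\mathcal W$, because every $u_\beta$ does. By the representation theory of $\mathfrak{sl}_2$, the map $\mathcal N^{n-2j}$ is injective on the space of weight $2j-n$ when $j<n/2$. Hence $D_j\le D_{n-j}$ for these $j$.

Now $D_1=R$. On the other hand, as $t$ runs over the eigenvalues of $T$, the adjugates of the matrices $T-tI$ are non-zero multiples of the $n$ eigenprojections. The adjugates of $BT-tB$ are thus linearly independent, and $D_{n-1}\ge n$. Since $n\ge4$, we obtain
$$2d-nD=\sum_{j<n/2}(n-2j)(D_{n-j}-D_j)\ge(n-2)R\ge1.\qedhere$$
\end{proof}

\begin{lemma}\label{L82}
Let $0<\zeta\le1/(2d+1)$, and let $\eta>0$ be small in terms of $\zeta$. Suppose that $Y\ge1$ and $X_0\ge Y^\zeta$. Let $\fE$ be the set of $\alpha\in\fU$ with
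$$\Delta(\Lambda(X_0,\alpha))\le Y^\eta\qquad\text{and}\qquad\Delta(\Lambda(X_0Y,\alpha))\ge Y^{n-\eta}.$$
Then $\mes(\fE)\ll Y^{-n-\eta}$.
\end{lemma}

\begin{proof}
We may suppose that $Y$ is large. By \eqref{3.2}, for each $\alpha\in\fE$ there is a vector $\bl\in\wedge^n\Lambda(X_0,\alpha)$ with
\begin{equation}\label{8.1}
\bl=\mu\bigl(\be+O(Y^{2\eta-2})\bigr),\qquad|\mu|\le Y^\eta,\qquad\mu\ne0 .
\end{equation}
Put $Z=Y^\zeta$, $X_1=X_0/Z$ and $r=Z^{-2+1/(2d)}$. Divide $\fU$ into equal cubes of side $\asymp rX_1^{-2}$, which we call \emph{blocks}. Divide each block into equal cubes of side $\asymp X_0^{-2}$, which we call \emph{cells}.

We first bound the proportion of a cell that $\fE$ can occupy. Fix a point $\alpha_0\in\fE$ in the cell, and write any other as $\alpha=\alpha_0+X_0^{-2}\beta$. Then $u_{-\beta}\bl$ has length $O(Y^\eta)$ and lies in $\wedge^n\Lambda(X_0,\alpha_0)$. The non-zero vectors of the latter have length $\gg Y^{-\eta}$, so there are $Y^{O(\eta)}$ possibilities for $u_{-\beta}\bl$. By \eqref{8.1}, each of them determines $A_\beta$, and hence $\beta$, to within $O(Y^{2\eta-2})$. The proportion in question is therefore
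\begin{equation}\label{8.2}
\ll Y^{-n+C_0\eta},
\end{equation}
where $C_0$ depends only on $n$.

It remains to show that few cells meet $\fE$. Discard a block if its centre $\alpha_0$ has $\Delta(\Lambda(X_1,\alpha_0))>Z^{1/(4D)}$. The height of $\Lambda(X_1,\alpha)$ varies by a bounded factor on each block. By \eqref{7.2}, the discarded blocks have total measure $O(Z^{-1/(8D)})$.

In a remaining block with centre $\alpha_0$, take any $D$ points $\alpha_0+X_1^{-2}\beta_i$ of $\fE$. Thus $|\beta_i|\ll r$. Apply $u_{-\beta_i}a_Z^{-1}$ to the corresponding vectors \eqref{8.1}. We obtain elements
$$\bl_i'=\mu_iZ^n\bigl(u_{-\beta_i}\be+O(Y^{-1})\bigr)$$
of $\wedge^n\Lambda(X_1,\alpha_0)$. Since $Y\ge Z^{2d+1}$, Lemma \ref{L81} gives
$$|\bl_1'\wedge\cdots\wedge\bl_D'|\ll(Y^\eta Z^n)^D(r^d+Y^{-1})\ll Y^{D\eta}Z^{-1/2},$$
the product being taken in $\wedge^D(\wedge^n\R^{2n})$.

The non-zero vectors of $\wedge^n\Lambda(X_1,\alpha_0)$ have length $\gg Z^{-1/(4D)}$. If the $\bl_i'$ were independent, Minkowski's theorem would show that their product has length $\gg Z^{-1/4}$. When $\eta<\zeta/(8D)$, the product must therefore vanish. It follows that $\Psi(\beta_1,\ldots,\beta_D)\ll Y^{-1}$, and hence
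$$\Psi(\beta_1/r,\ldots,\beta_D/r)\ll Y^{-1}r^{-d}\le Z^{-1}.$$

In the variable $\beta/r$, the block has side $\asymp1$ and its cells have side $\asymp Z^{-1/(2d)}$. Let $\mathfrak F$ be the union of the cells meeting $\fE$, expressed in this variable. Then $\Psi\ll Z^{-1/(2d)}$ throughout $\mathfrak F^D$. A fixed non-zero polynomial of degree $d$ has modulus at most $\delta$ on a subset of a bounded box of measure $O(\delta^{1/d})$. Hence $\mes(\mathfrak F)\ll Z^{-1/(2d^2D)}$.

The cells meeting $\fE$ thus have total measure $O(Y^{-\zeta\delta_2})$, where $\delta_2>0$ depends only on $Q$. In view of \eqref{8.2}, the lemma follows when $(C_0+1)\eta\le\zeta\delta_2$.
\end{proof}

\begin{lemma}\label{L83}
There is $\delta>0$ such that, whenever $1\le H\le X^{n-\varpi}$,
$$\mes\{\alpha\in\fU:\Delta(\Lambda(X,\alpha))>H\}\ll H^{-1-\delta}.$$
\end{lemma}

\begin{proof}
We may suppose that $H$ is large. Put $\zeta=\min\{1/(2d+1),\varpi/(2n)\}$, and take $\eta\le\varpi/2$ as in Lemma \ref{L82}. Apply Lemma \ref{L71} with $\varepsilon=\theta\eta/2$.

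By Markov's inequality, the sets $\fU(Y)$ with $Y^{n-\eta}>H$ contribute
$$\ll H^{\theta-1}H^{-\theta(n-\eta/2)/(n-\eta)}\le H^{-1-\theta\eta/(2n)}.$$

Suppose instead that $Y^{n-\eta}\le H$, and that $\alpha\in\fU(Y)$ has $\Delta(\Lambda(X,\alpha))>H$. The map $a_Y$ multiplies heights by at most $Y^n$, and so $Y\gg H^{1/n}$. In particular $Y$ is large. Since $(1+\zeta)(n-\varpi)\le n-\eta$, we also have $Y^{1+\zeta}\le X$. Thus $\alpha$ lies in the set $\fE$ of Lemma \ref{L82}, with $X_0=X/Y$. Summing $Y^{-n-\eta}$ over the powers $Y\gg H^{1/n}$ of $U$, we obtain a contribution $O(H^{-1-\eta/n})$.
\end{proof}

\section{The minor arcs}
For $\beta\in\Z^R$ with $\det A_\beta\ne0$, let $\mathcal S_\beta\subset G$ be the group of matrices
$$\begin{pmatrix}t_1I&t_2A_\beta^{-1}\\ t_3A_\beta&t_4I\end{pmatrix}\qquad(t_1t_4-t_2t_3=1).$$
It is isomorphic to ${\rm SL}_2(\R)$. It contains the diagonal elements $a_X$, and the unipotent elements $u_{t\beta}$ that they expand.

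We need the following consequence of Ratner's orbit closure theorem \cite{Rat} and of Shah's theorem \cite[Theorem 1.4]{Sha}. For every $z\in G/\Gamma$, the closure of $\mathcal S_\beta z$ carries an $\mathcal S_\beta$-invariant probability measure $\mu_z$ such that
\begin{equation}\label{9.1}
\lim_{X\to\infty}\int_0^1\varphi(a_Xu_{t\beta}z)\d t=\int\varphi\d\mu_z
\end{equation}
for all bounded continuous functions $\varphi$.

\begin{lemma}\label{L91}
For each bounded continuous $\varphi$ on $G/\Gamma$, the limit
$$\lim_{X\to\infty}\int_{[0,1)^\nu}\varphi(a_Xu_\alpha\Gamma)\d\alpha$$
exists, and has the same value for $\nu=R$ as for $\nu=R^*$.
\end{lemma}

\begin{proof}
The integrand is periodic in $\alpha$. We may therefore replace $\alpha$ by $\alpha+t\beta$ and average over $t\in[0,1]$. By \eqref{9.1} and dominated convergence, the limit exists and defines an $\mathcal S_\beta$-invariant probability measure $\mu^{(\nu)}$. This measure does not depend on $\beta$. Hence it is invariant under the group $\mathcal H$ generated by all the $\mathcal S_\beta$.

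The group $\mathcal H$ is generated by unipotent one-parameter subgroups defined over $\Q$. It is therefore the identity component of the real points of a $\Q$-group with no non-trivial characters. By the theorem of Borel and Harish-Chandra \cite{BHC}, the orbit $\mathcal H\Gamma/\Gamma$ has finite volume, and so it is closed. It carries exactly one $\mathcal H$-invariant probability measure.

It now suffices to show that $u_\alpha\in\mathcal H$ for all $\alpha\in\R^{R^*}$, for then both measures are supported on this orbit. Let $\mathcal N(A)$ be the map $(x,y)\mapsto(0,Ax)$, and let $\mathcal N'$ be the map $(x,y)\mapsto(B^{-1}y,0)$. The Lie algebra of $\mathcal H$ contains $\mathcal N'$, and it contains $\mathcal N(A_\beta)$ for all $\beta\in\R^R$. Since
$$\bigl[[\mathcal N(BT),\mathcal N'],\mathcal N(BT^j)\bigr]=2\mathcal N(BT^{j+1}),$$
it contains every $\mathcal N(BT^j)$, as required.
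\end{proof}

Fix $H\ge1$. Let $\varphi_H$ be the product of $F$ with a continuous function from $G/\Gamma$ to $[0,1]$ that equals $1$ where the height is at most $H$, and vanishes where it exceeds $2H$. Then $\varphi_H\ll H$ by \eqref{3.1}.

By Lemma \ref{L33}, the height of $a_Xu_\alpha\Z^{2n}$ is at most $X^{n-\varpi}$ on $\fm_\nu$. We apply Lemma \ref{L83} to dyadic ranges of heights exceeding $H$. When $\nu=R^*$, we do so with the last $R^*-R$ coordinates fixed, and then integrate over these. In both cases we obtain
$$\int_{\fm_\nu}F(a_Xu_\alpha\Gamma)\d\alpha=\int_{[0,1)^\nu}\varphi_H(a_Xu_\alpha\Gamma)\d\alpha+O\bigl(H^{-\delta}+H\mes(\fM_\nu)\bigr).$$
Subtract the formulae for $\nu=R$ and $\nu=R^*$, let $X\to\infty$, and then let $H\to\infty$. From \eqref{3.1}, \eqref{3.3} and Lemma \ref{L91}, we deduce that
$$\int_{\fm_R}|f(\alpha)|^2\d\alpha=\int_{\fm_{R^*}}|f(\alpha)|^2\d\alpha+o(X^n).$$

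The major arcs of the larger system are negligible. Indeed, since $R^*\ge n$, the trivial bound for $f$ and \eqref{3.3} give
$$\int_{\fM_{R^*}}|f(\alpha)|^2\d\alpha\ll X^{2n-2R^*}P^{2R^*+1}=o(X^n).$$
By orthogonality, the integral of $|f|^2$ over $[0,1)^{R^*}$ is the sum in Lemma \ref{L32}. Therefore
$$\int_{\fm_R}|f(\alpha)|^2\d\alpha=(\fL(w)+o(1))X^n.$$
Together with \eqref{4.1}, this proves Theorem \ref{T2}.

\end{document}
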